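\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{thm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sO}{\mathscr O}
\newcommand{\sH}{\mathscr H}
\newcommand{\cc}{\mathrm c}
\newcommand{\HH}{\mathrm H}
\newcommand{\dd}{\mathrm d}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
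\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Isom}{Isom}

\title[Stability of the characterization of torus quotients]{Stability of the numerical characterization of complex torus quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A compact Ricci-flat K\"ahler manifold whose normalized second Chern number is small is shown to be Gromov--Hausdorff close to a finite quotient of a flat torus. The required smallness does not depend on the volume, so that arbitrary collapsing is allowed. Under a lower volume bound we prove a gap theorem: such a manifold is a crepant resolution of the quotient of a complex torus by a finite group acting freely in codimension two. The main tool is an estimate for geodesic triangles which needs no pointwise control of the curvature.
\end{abstract}

\maketitle

\section{Introduction}

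Consider a compact K\"ahler manifold $X$ of dimension $n\ge2$ whose real first Chern class vanishes. By~\cite{Yau78}, each K\"ahler class $\alpha$ contains a unique Ricci-flat metric $\omega$, and
\[ \cc_2(X)\cdot\alpha^{n-2}=\kappa_n\int_X|\Rm(\omega)|^2\,\omega^n \]
for a constant $\kappa_n>0$. Hence this number is zero exactly when $X$ is an \'etale quotient of a complex torus. Claudon, Graf and Guenancia~\cite{CGG22} extended the criterion to klt K\"ahler spaces that are smooth in codimension two. In that setting it singles out the quotients of tori by finite groups acting freely in codimension two.

The present article is about what happens when $\cc_2(X)\cdot\alpha^{n-2}$ is small rather than zero. Writing $D$ for the diameter of $(X,\omega)$, we use the scale invariant quantities
\[ E(X,\alpha)=D^4\,\frac{\cc_2(X)\cdot\alpha^{n-2}}{\alpha^n},\qquad V(X,\alpha)=\frac{\alpha^n}{D^{2n}}. \]
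There are two difficulties. For $n\ge3$ the exponent $2$ is below the critical exponent for the curvature, and $E$ can tend to zero while the curvature blows up on an asymptotically dense set. Moreover $V$ can tend to zero at the same time, see Example~\ref{example}. Nevertheless, only torus quotients appear in the limit.

\begin{bigthm}[Stability]\label{thmA}
For every $n$ and every $\delta>0$ there is $\ep=\ep(n,\delta)>0$ with the following property. Let $X$ be a compact K\"ahler manifold of dimension $n$ with $\cc_1(X)=0\in\HH^2(X,\R)$, equipped with the Ricci-flat metric in a class $\alpha$ such that $E(X,\alpha)\le\ep$.
\begin{enumerate}
\item[(A.1)] There are a flat real torus $T$ of dimension at most $2n$ and a finite group $G$ of isometries of $T$ such that $d_{GH}(X,T/G)\le\delta D$.
\item[(A.2)] For all $x$ outside a set of volume at most $\delta\vol(X)$ and for \emph{all} $0<r\le D$, the ball $B(x,r)$ is at Gromov--Hausdorff distance at most $\delta r$ from a ball in the quotient of $\R^{2n}$ by a closed group of isometries.
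\end{enumerate}
\end{bigthm}

If the volume is bounded below, the conclusion becomes exact. The singular spaces of~\cite{CGG22} then account for all smooth manifolds with small second Chern number.

\begin{bigthm}[Gap theorem]\label{thmB}
For every $n$ and every $v>0$ there is $\ep=\ep(n,v)>0$ with the following property. Let $X$ be a compact K\"ahler manifold of dimension $n$ with $\cc_1(X)=0\in\HH^2(X,\R)$.
\begin{enumerate}
\item[(B.1)] If some K\"ahler class satisfies $V(X,\alpha)\ge v$ and $E(X,\alpha)\le\ep$, then $X$ is a crepant resolution of $T/G$, where $T$ is a complex $n$-torus and $G$ is a finite group acting holomorphically on $T$, freely in codimension two.
\item[(B.2)] Conversely, if $X$ is such a resolution, it carries K\"ahler classes $\alpha_t$ such that $E(X,\alpha_t)\to0$ and $V(X,\alpha_t)$ is bounded away from zero.
\end{enumerate}
\end{bigthm}

Resolutions of this kind are rare. Oguiso~\cite{Ogu96} showed that there are exactly two simply connected ones in dimension three. They are denoted by $X_3$ and $X_7$, and they resolve quotients of abelian threefolds by groups of order $3$ and $7$.

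\begin{bigcor}[Uniform positivity of $\cc_2$]\label{corC}
Let $X$ be as in Theorem~\ref{thmB}. Assume that $X$ is a simply connected threefold other than $X_3$ and $X_7$, or a simply connected projective fourfold, or that $h^{1,1}(X)=1$ and $\cc_2(X)\ne0\in\HH^4(X,\R)$. Then every K\"ahler class with $V(X,\alpha)\ge v$ satisfies
\[ \cc_2(X)\cdot\alpha^{n-2}\ \ge\ \ep(n,v)\,v^{2/n}\,(\alpha^n)^{1-2/n}. \]
\end{bigcor}

\subsection*{Strategy of proof}

A collapsed manifold of bounded curvature is usually studied by pulling the metric back to a tangent space. Here the exponential map has no a priori regularity. We control it in measure instead, as follows.

\begin{itemize}
\item The Bochner formula turns smallness of $|\Rm|$ in $L^2$ into smallness in $W^{1,1}$. This norm governs one-parameter families of geodesics, and so most geodesic triangles close up as they would in Euclidean space (Proposition~\ref{triangles}).
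\item The exponential map at a well chosen point then converges in measure to a $1$-Lipschitz map from $\R^{2n}$ to the limit space. Triangles with one minimizing side show that this map is a quotient by a group of isometries (Theorem~\ref{flat limits}). This gives Theorem~\ref{thmA}. The K\"ahler condition has not been used so far.
\item In the noncollapsed case, a Chern--Simons invariant shows that $G$ acts freely in codimension two. The complement of a tube around the fixed locus is then pseudoconcave enough for all nearby complex structures to come from tori (Proposition~\ref{rigidity}).
\item This yields a holomorphic map from a large open subset of a torus to $X$. It extends meromorphically by a theorem of Ivashkovich~\cite{Iva92}, and the induced map on the quotient is the inverse of the resolution in Theorem~\ref{thmB}.
\end{itemize}

\subsection*{Relation to earlier and recent work}

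The case $\cc_2(X)\cdot\alpha^{n-2}=0$ is now understood for all klt K\"ahler spaces with $\cc_1=0$, in terms of orbifold Chern classes. We refer to~\cite{SBW94,GKP16,LT18,CGG22}, and to~\cite[Theorem~7.1]{GP26} and the references given there for the general statement. The projective manifolds in Theorem~\ref{thmB} were known to be characterized by the vanishing of $\cc_2$ against a nef and big divisor~\cite{SBW94,LT18}. They were studied by Oguiso~\cite{Ogu96} and Gachet~\cite{Gac22}.

The model for Theorem~\ref{thmA} is Gromov's theorem on almost flat manifolds~\cite{Gro78}. Its integral versions, such as~\cite{DPW00}, use $L^p$ norms with $p$ at least half the real dimension. For $p=2$ this means real dimension four, where Cheeger and Tian~\cite{CT06} have much stronger results. Below the critical exponent there is the theory of Cheeger, Colding and Tian~\cite{CCT02}, and Chen and Donaldson~\cite[Proposition~7]{CD11} proved that $L^1$-flat limits are Euclidean orbifolds. The latter result is the closest to Theorem~\ref{thmA}. Both works concern noncollapsed limits, and the point of Theorem~\ref{thmA} is that this assumption is absent. For sequences of flat manifolds, (A.1) is due to Bettiol, Derdzinski and Piccione~\cite{BDP17}.

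Very recently, Dai and Liu~\cite{DL26} proved that noncollapsed K\"ahler limits are normal complex spaces, along with a finiteness theorem for deformation types. One of their results is used in the last step of the proof of (B.1). Without it, our argument shows that $X$ is bimeromorphic to $T/G$. The use of differential characters in that proof is borrowed from~\cite{CCT02}, and Proposition~\ref{rigidity} is an analytic relative of Schlessinger's rigidity theorem for quotient singularities~\cite{Sch71}.

\subsection*{Open problems}

We have not been able to remove the volume bound from Theorem~\ref{thmB}. This question and a singular variant are discussed in Section~\ref{sec open}.

\section{Geodesic triangles on Ricci-flat manifolds}\label{sec triangles}

This section and the next one are Riemannian. Manifolds are connected, and $C$ denotes constants that do not depend on the index $i$.

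\begin{setup}\label{setup}
Let $(M_i,g_i,p_i)$ be complete pointed Ricci-flat manifolds of real dimension $N$. Let $\mu_i$ be the Riemannian measure divided by $\vol B(p_i,1)$. A sequence of functions $f_i\ge0$ on $M_i$ is called \emph{negligible} if
\[ \int_{B(p_i,R)}f_i\,\dd\mu_i\longrightarrow0\qquad\text{for every }R>0. \]
We assume that $|\Rm(g_i)|^2$ is negligible.

We record three standard facts, dropping the index $i$. First, the Bishop--Gromov inequality bounds $\mu(B(x,r))$ above and below by positive constants depending only on $N$, $r$ and $d(p,x)$. Second, the geodesic flow preserves the Liouville measure, so for $f\ge0$ and $t\in[0,1]$,
\begin{equation}\label{liouville}
\int_{B(p,S)}\int_{\{v\in T_xM,\ |v|\le R\}}f(\exp_x tv)\,\dd v\,\dd\mu(x)\le CR^N\int_{B(p,S+R)}f\,\dd\mu.
\end{equation}
Third, let $\gamma_{xy}\colon[0,1]\to M$ be the minimizing geodesic from $x$ to $y$, which is unique for almost all pairs. Then for $s\in[0,1]$,
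\begin{equation}\label{segment}
\iint_{B(p,S)^2}f(\gamma_{xy}(s))\,\dd\mu(x)\,\dd\mu(y)\le2^N\mu(B(p,S))\int_{B(p,3S)}f\,\dd\mu.
\end{equation}
This is the segment inequality of Cheeger and Colding~\cite{CC96}. For $s\ge1/2$ it holds because $y\mapsto\gamma_{xy}(s)$ is injective off the cut locus of $x$, with Jacobian at least $s^N$. For $s\le1/2$ one exchanges $x$ and $y$.
\end{setup}

\begin{lem}[Gain of a derivative]\label{gain}
In Setup~\ref{setup}, there are smooth functions $w_i\ge|\Rm(g_i)|$ such that $w_i+|\nabla w_i|$ is negligible.
\end{lem}

\begin{proof}
Set $w=w_i=(i^{-2}+|\Rm|^2)^{1/2}$, so that $w^2$ is negligible. A Ricci-flat metric satisfies $\Delta|\Rm|^2\ge2|\nabla\Rm|^2-C|\Rm|^3$. As $|\nabla w|\le|\nabla\Rm|$, we get $\Delta w\ge-Cw^2$.

Let $\chi\colon M_i\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $B(p,R)$ and to $0$ outside $B(p,R+1)$. Multiply the inequality by $\chi^2w/(1+w)$ and integrate by parts:
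\[ \int\chi^2\frac{|\nabla w|^2}{(1+w)^2}\,\dd\mu\le C\int\chi^2w^2\,\dd\mu+2\int\chi\frac{|\nabla w|}{1+w}\cdot w|\nabla\chi|\,\dd\mu. \]
The last term is at most half the left-hand side plus $2\int w^2|\nabla\chi|^2\dd\mu$. Hence $|\nabla w|^2/(1+w)^2$ is negligible. The integrals of $(1+w)^2$ over $B(p,R)$ are bounded, so the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

A \emph{frame} at $x$ is a linear isometry $u\colon\R^N\to T_xM$. For $\xi\in\R^N$ we write $e_u(\xi)=\exp_x(u\xi)$. We denote by $u\cdot\xi$ the frame at $e_u(\xi)$ obtained from $u$ by parallel transport along $s\mapsto e_u(s\xi)$. On a flat manifold, $e_{u\cdot\xi}(\eta)=e_u(\xi+\eta)$. The next result bounds the failure of this identity. It holds for \emph{every} $\xi$, which matters because on a collapsed manifold the initial vectors of minimizing geodesics form a set of very small measure.

\begin{prop}[Closing up triangles]\label{triangles}
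In Setup~\ref{setup}, for every $R>0$ there is a negligible sequence $h_{i,R}$ such that for every frame $u$ of $M_i$ and every $|\xi|\le R$,
\[ \int_{|\eta|\le R}d\big(e_{u\cdot\xi}(\eta),e_u(\xi+\eta)\big)\,\dd\eta\le\int_0^1h_{i,R}\big(e_u(s\xi)\big)\,\dd s. \]
\end{prop}

\begin{proof}
Constants in this proof depend only on $N$ and $R$. Let $w=w_i$ be as in Lemma~\ref{gain} and set $W=w+|\nabla w|$. Fix $|\eta|\le R$ and consider the family of geodesics
\[ \sigma(s,t)=e_{u\cdot s\xi}\big(t(\eta+(1-s)\xi)\big),\qquad(s,t)\in[0,1]^2. \]
The path $s\mapsto\sigma(s,1)$ joins $e_u(\xi+\eta)$ to $e_{u\cdot\xi}(\eta)$. We claim that
\begin{equation}\label{one triangle}
d\big(e_{u\cdot\xi}(\eta),e_u(\xi+\eta)\big)\le C_0Q,\qquad\text{where }Q=\iint_{[0,1]^2}W\circ\sigma\,\dd s\,\dd t.
\end{equation}

For fixed $s$, write the Jacobi field $\partial_s\sigma$ in the parallel frame along $\sigma(s,\cdot)$ that starts at $u\cdot s\xi$. This gives a function $y\colon[0,1]\to\R^N$ with
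\[ y(0)=\xi,\qquad y'(0)=-\xi,\qquad|y''|\le C\,(w\circ\sigma)\,|y|. \]
Thus $y(t)=(1-t)\xi+\int_0^t(t-\tau)y''(\tau)\,\dd\tau$. Put $I(s)=\int_0^1w(\sigma(s,t))\,\dd t$. Whenever $I(s)\le1$, Gronwall's lemma gives $|y|\le C_1$, and therefore
\begin{equation}\label{bootstrap}
|\partial_s\sigma(s,1)|\le CI(s),\qquad|I'(s)|\le C_1\int_0^1|\nabla w|(\sigma(s,t))\,\dd t.
\end{equation}
Choose $s_0$ with $I(s_0)\le Q$. By the second inequality, $I\le(1+C_1)Q$ on any interval containing $s_0$ on which $I\le1$. If $(1+C_1)Q<1$, it follows by continuity that $I<1$ on all of $[0,1]$. Integrating the first inequality in~\eqref{bootstrap} then gives~\eqref{one triangle}. If $(1+C_1)Q\ge1$, then~\eqref{one triangle} is trivial, since its left-hand side is at most $4R$.

Now integrate~\eqref{one triangle} over $\eta$. For fixed $s$, the map $\eta\mapsto\partial_t\sigma(s,0)$ is an isometry from the ball $\{|\eta|\le R\}$ into the ball of radius $2R$ in the tangent space at $e_u(s\xi)$. So the proposition holds with
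\[ h_{i,R}(x)=C_0\int_0^1\int_{\{v\in T_xM_i,\ |v|\le2R\}}W(\exp_xtv)\,\dd v\,\dd t, \]
which is negligible by Lemma~\ref{gain} and~\eqref{liouville}.
\end{proof}

\section{Limits of collapsing sequences}\label{sec limits}

In this section we prove Theorem~\ref{thmA}. It is a consequence of the following statement.

\begin{thm}[Flatness of the limit]\label{flat limits}
In Setup~\ref{setup}, every pointed Gromov--Hausdorff limit $Z$ of $(M_i,p_i)$ is isometric to $\R^N/\Gamma$ for a closed subgroup $\Gamma\subset\Isom(\R^N)$.
\end{thm}

\begin{proof}
We realize the convergence inside a fixed proper metric space and pass to subsequences without mention. The translation by $\xi\in\R^N$ is denoted by $\tau_\xi$.

\emph{Step 1: Choice of base points.}
Fix a countable basis of the topology of $Z$ consisting of balls $B^a$, and balls $B^a_i\subset M_i$ of the same radii whose centres converge to those of the $B^a$. Pick points $x_i\in B(p_i,1)$ and $x_i^a\in B_i^a$ independently at random, according to the normalized volume. Let $u_i$ and $v_i^a$ be frames at these points.

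For $\xi\in\R^N$, join $x_i^a$ to $e_{u_i}(\xi)$ by a minimizing geodesic $s\mapsto e_{v_i^a}(s\zeta)$. The frames $v_i^a\cdot\zeta$ and $u_i\cdot\xi$ sit at the same point, so $u_i\cdot\xi=(v_i^a\cdot\zeta)\circ k$ for some $k\in\mathrm O(N)$. Let $g^a_{i,\xi}$ be the isometry $\eta\mapsto\zeta+k\eta$. By construction,
\begin{equation}\label{length}
|g^a_{i,\xi}(0)|=d\big(x_i^a,e_{u_i}(\xi)\big).
\end{equation}
For each $a$ and each integer $R>0$, consider the quantities
\begin{align}
&\iint_{|\xi|,|\eta|\le R}d\big(e_{u_i\cdot\xi}(\eta),\,e_{u_i}(\xi+\eta)\big)\,\dd\eta\,\dd\xi,\label{first}\\
&\iint_{|\xi|,|\eta|\le R}d\big(e_{u_i\cdot\xi}(\eta),\,e_{v_i^a}(g^a_{i,\xi}\eta)\big)\,\dd\eta\,\dd\xi.\label{second}
\end{align}
They do not depend on the choice of frames, and their expectations tend to zero. For~\eqref{first} this follows from Proposition~\ref{triangles} and~\eqref{liouville}. For~\eqref{second}, apply Proposition~\ref{triangles} to the frame $v_i^a$ and the vector $\zeta$. It bounds the inner integral by $\int_0^1h_{i,R'}(\gamma_{xy}(s))\,\dd s$, where $x=x_i^a$, $y=e_{u_i}(\xi)$ and $R'$ depends only on $R$ and $a$. By independence and~\eqref{liouville}, the pair $(x,y)$ is distributed with bounded density with respect to $\mu_i\otimes\mu_i$ on a bounded set. So~\eqref{segment} applies.

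Enumerate the quantities~\eqref{first} and~\eqref{second} as $Y_{i,1},Y_{i,2},\dots$ For each $i$, choose the points so that $\sum_m2^{-m}\min(Y_{i,m},1)$ is at most its expectation. Then all of~\eqref{first} and~\eqref{second} tend to zero. We may also assume that $x_i^a\to z^a$. The points $z^a$ are dense in $Z$.

\emph{Step 2: The limit of the exponential map.}
Since $d(e_{u_i}(\xi),e_{u_i\cdot\xi}(\eta))\le|\eta|$, the vanishing of~\eqref{first} in the limit implies that
\begin{equation}\label{almost lipschitz}
\big(d(e_{u_i}(\xi),e_{u_i}(\xi'))-|\xi-\xi'|\big)_+\longrightarrow0\quad\text{in }L^1_{\rm loc}(\R^N\times\R^N).
\end{equation}
We may assume that for $\xi$ in a countable dense set, this convergence holds in $L^1_{\rm loc}$ with respect to $\xi'$ and $e_{u_i}(\xi)$ converges. Covering a given ball by small balls centred in that dense set shows that $(e_{u_i})$ is a Cauchy sequence in $L^1_{\rm loc}$. By~\eqref{almost lipschitz}, its limit is represented by a $1$-Lipschitz map $\Phi\colon\R^N\to Z$. Set
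\[ \Gamma=\{\gamma\in\Isom(\R^N)\mid\Phi\circ\gamma=\Phi\}. \]
This is a closed subgroup, and $\Phi$ induces a $1$-Lipschitz map $\bar\Phi\colon\R^N/\Gamma\to Z$.

\emph{Step 3: $\bar\Phi$ is an isometry.}
By Step~1, we may assume that there is a set $A\subset\R^N$ of full measure such that for all $\xi\in A$ and all $a$,
\begin{equation}\label{charts}
e_{u_i}(\xi)\to\Phi(\xi)\qquad\text{and}\qquad e_{v_i^a}\circ g^a_{i,\xi}\to\Phi\circ\tau_\xi\ \text{ in }L^1_{\rm loc}.
\end{equation}
Fix $a$ and $\xi,\xi'\in A$. By~\eqref{length}, a subsequence of $k_i=(g^a_{i,\xi})^{-1}g^a_{i,\xi'}$ converges to an isometry $k$ with
\[ |k(0)|\le d(z^a,\Phi(\xi))+d(z^a,\Phi(\xi')). \]
The $k_i$ preserve Lebesgue measure and $\Phi$ is continuous. Composing~\eqref{charts} with $k_i$ therefore gives $\Phi\circ\tau_\xi\circ k=\Phi\circ\tau_{\xi'}$. So $\tau_\xi k\tau_{\xi'}^{-1}$ belongs to $\Gamma$. It maps $\xi'$ to $\xi+k(0)$, whence
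\[ \dist(\Gamma\xi,\Gamma\xi')\le d(z^a,\Phi(\xi))+d(z^a,\Phi(\xi')). \]
Taking the infimum over $a$ yields $\dist(\Gamma\xi,\Gamma\xi')\le d(\Phi(\xi),\Phi(\xi'))$. As $A$ is dense, $\bar\Phi$ preserves distances. Its image is closed because $\R^N/\Gamma$ is complete.

Finally, fix $\xi\in A$ and let $g$ be a limit point of $g^a_{i,\xi}$. The inequality $d(e_{v_i^a}(\zeta),x_i^a)\le|\zeta|$ and~\eqref{charts} give $d(\Phi(\xi+\eta),z^a)\le|g\eta|$ for all $\eta$. Taking $\eta=g^{-1}(0)$, we see that $z^a$ is in the image of $\Phi$. Hence $\bar\Phi$ is surjective.
\end{proof}

The next lemma is known, cf.~\cite{BDP17}. We include a short proof.

\begin{lem}[Compact quotients]\label{cocompact}
If $\Gamma\subset\Isom(\R^N)$ is closed and $\R^N/\Gamma$ is compact, then $\R^N/\Gamma$ is isometric to the quotient of a flat torus of dimension at most $N$ by a finite group of isometries.
\end{lem}

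\begin{proof}
View the Lie algebra $\mathfrak g$ of $\Gamma$ as a space of Killing fields, and let $\mathfrak t\subset\mathfrak g$ consist of the constant ones. Then $\Gamma$ acts on the Euclidean space $\R^N/\mathfrak t$ with the same quotient. Its image in $\Isom(\R^N/\mathfrak t)$ is closed, because a sequence in $\Gamma$ with bounded image becomes bounded after multiplication by translations in $\mathfrak t$. By induction on $N$ we may thus assume $\mathfrak t=0$.

Then $K\mapsto|\nabla K|$ is a $\Gamma$-invariant Euclidean norm on $\mathfrak g$. If $(K_j)$ is an orthonormal basis, the function $\sum_j|K_j(x)|^2$ is $\Gamma$-invariant, hence bounded. So the affine vector fields $K_j$ are constant, which means that $\mathfrak g=0$. Thus $\Gamma$ is discrete, and Bieberbach's theorem applies.
\end{proof}

\subsection*{Proof of Theorem~\ref{thmA}}

Scale so that $D=1$. Suppose that $(X_i,\alpha_i)$ is a sequence of counterexamples for some $\delta$, with $E_i=E(X_i,\alpha_i)\to0$. The average of $|\Rm|^2$ over $X_i$ is $E_i/\kappa_n$, so we are in Setup~\ref{setup}. By Gromov's compactness theorem, Theorem~\ref{flat limits} and Lemma~\ref{cocompact}, statement (A.1) holds for large $i$.

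Let $S_i$ be the set of $x\in X_i$ such that the average of $|\Rm|^2$ over every ball centred at $x$ is at most $E_i^{1/2}$. The measure is uniformly doubling, so the maximal inequality bounds the relative volume of $X_i\setminus S_i$ by $CE_i^{1/2}$. Since (A.2) fails, for large $i$ there are $x_i\in S_i$ and $r_i\le1$ such that $B(x_i,r_i)$ is not $\delta r_i$-close to a ball of the required kind. But $(X_i,r_i^{-2}g_i,x_i)$ again satisfies Setup~\ref{setup}. This contradicts Theorem~\ref{flat limits}.\qed

\begin{exa}\label{example}
Let $F$ be the elliptic curve with an automorphism of order three fixing the origin. The threefold $X_3$ is the blow-up of the $27$ singular points of $F^3/\Z_3$, where the action is diagonal. Every flat K\"ahler metric on $F^3/\Z_3$ is a Gromov--Hausdorff limit of Ricci-flat metrics on $X_3$~\cite{RZ11}, along which $E\to0$ by the proof of (B.2). Shrinking one or two factors and taking a diagonal sequence, we obtain collapsing metrics on $X_3$ with $E\to0$ and with limit $F^2/\Z_3$ or $F/\Z_3$.

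The lines in the exceptional planes have area tending to zero, so by the Gauss--Bonnet formula the curvature blows up on them. On $X_3\times X_3$, one can let the diameter of the second factor tend to zero slowly enough that $E$ still tends to zero. The curvature then blows up on an asymptotically dense set.
\end{exa}

\begin{rem}
It would not be enough to assume in Theorem~\ref{thmA} that $D^{4-2n}\cc_2(X)\cdot\alpha^{n-2}$ is small, as the product of a fixed K3 surface with a small torus shows.
\end{rem}

\section{Complex structures on complements of subtori}\label{sec rigidity}

\begin{setup}\label{setup torus}
Let $(T,J)$ be a complex $n$-torus with a flat K\"ahler metric $g$, and let $G$ be a finite group of holomorphic isometries. Let $\Sigma\ne\emptyset$ be a $G$-invariant analytic subset whose irreducible components $L_j$ are translates of subtori of codimension at least three. Put
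\[ \rho=\prod_j\chi\big(\dist(\cdot,L_j)^2\big), \]
where $\chi$ is smooth and nondecreasing, $\chi(t)=t$ near $0$, and $\chi$ is constant beyond a small value of $t$. The function $\rho$ is smooth and $G$-invariant, and it vanishes exactly on $\Sigma$.
\end{setup}

\begin{lem}[Pseudoconcavity]\label{concave}
There is $c_0>0$ such that on $\{0<\rho\le c_0\}$ we have $\dd\rho\ne0$, and $\mathrm i\partial\dbar\rho$ has at least three positive eigenvalues.
\end{lem}

\begin{proof}
It suffices to show that any sequence of points $z\notin\Sigma$ converging to a point of $\Sigma$ has a subsequence along which both properties hold. In linear coordinates centred at the limit, $\varphi=\log\rho$ is the sum of a smooth function and of the plurisubharmonic functions $\log|P_jz|^2$. Here $L_j$ runs over the components through the origin, and $P_j$ is the orthogonal projection with kernel $L_j$.

We may assume that $r=|P_1z|$ is the smallest of the $|P_jz|$, and that $|P_jz|/r$ is bounded for $j$ in a set $I$ and tends to infinity for the other $j$. Let $v$ be the orthogonal projection of $z$ to $(\bigcap_{j\in I}L_j)^\perp$. Then $P_jv=P_jz$ for $j\in I$, and hence $|v|\le Cr$. It follows that
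\[ \partial\varphi(v)=\#I+o(1). \]
In particular $\dd\rho\ne0$.

The space $W=(L_1+\C z)^\perp$ has dimension at least two and does not contain $v$. For $e\in W$ and $t\in\C$, the Levi form of $\log|P_1z|^2$ takes the value $|e|^2/r^2$ on $e+tv$. Therefore the form $\rho^{-1}\mathrm i\partial\dbar\rho=\mathrm i\partial\dbar\varphi+\mathrm i\partial\varphi\wedge\dbar\varphi$ is bounded below on $e+tv$ by
\[ |e|^2/r^2+|\partial\varphi(e)+t\,\partial\varphi(v)|^2-C|e+tv|^2. \]
As $|\partial\varphi(e)|\le C|e|/r$, the first two terms add up to at least $C^{-1}(|e|^2/r^2+|t|^2)$. The last one is at most $Cr^2(|e|^2/r^2+|t|^2)$ in absolute value. So the form is positive definite on $W\oplus\C v$ for small $r$.
\end{proof}

For $0<c<c_0$ set $U_c=\{\rho>c\}$. This is a domain with smooth boundary. It is homotopy equivalent to $T\setminus\Sigma$, hence connected. The Levi form of its boundary has at least two negative eigenvalues at each point.

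\begin{prop}[Rigidity]\label{rigidity}
In Setup~\ref{setup torus}, fix $0<c<c_0$ and write $U=U_c$. Let $J_i$ be $G$-invariant integrable complex structures on a neighbourhood of $\overline U$ that converge smoothly to $J$. Then for large $i$ there are
\begin{itemize}
\item complex tori $T_i$ with underlying real torus $T$, on which $G$ acts holomorphically and whose complex structures converge to $J$, and
\item $G$-equivariant holomorphic maps $a_i\colon(U,J_i)\to T_i$ that converge to the inclusion in $C^\infty_{\rm loc}(U)$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: Cohomology of $(U,J)$.}
For $q=0,1$, the restriction maps
\begin{equation}\label{restriction}
\HH^q(T,\sO)\longrightarrow\HH^q(T\setminus\Sigma,\sO)\longrightarrow\HH^q(U,\sO)
\end{equation}
are bijective. For the first map this is Scheja's theorem~\cite{Sch61}, valid for $q\le\operatorname{codim}\Sigma-2$. For the second it is the theorem of Andreotti and Grauert~\cite[Th\'eor\`eme~15]{AG62}, valid for $q\le m-2$ when $\mathrm i\partial\dbar\rho$ has $m$ positive eigenvalues on $\{0<\rho<c_0\}$.

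\emph{Step 2: Harmonic forms.}
We use the $\dbar$-Neumann problem on $(U,J_i)$ for the Hermitian metric $\frac12(g+J_i^*g)$, allowing $i=\infty$ with $J_\infty=J$. Recall the following from the theory of Kohn and H\"ormander~\cite[Chapters~II and~III]{FK72}. If the Levi form has at least $q+1$ negative eigenvalues everywhere, then $(0,q)$-forms in the domains of $\dbar_i$ and $\dbar_i^*$ satisfy
\begin{equation}\label{subelliptic}
\|\beta\|_{H^{1/2}(U)}\le C\big(\|\dbar_i\beta\|_{L^2}+\|\dbar_i^*\beta\|_{L^2}+\|\beta\|_{L^2}\big).
\end{equation}
Harmonic $(0,q)$-forms are then smooth on $\overline U$, and each $\dbar_i$-closed $L^2$ form is the orthogonal sum of a harmonic form and an element of the range of $\dbar_i$. The constant in~\eqref{subelliptic} depends only on finitely many derivatives of the data and on the size of the negative eigenvalues. So~\eqref{subelliptic} holds for $q=0,1$, uniformly for large $i$.

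Let $\sH_i$ be the space of harmonic $(0,1)$-forms. We claim that $\sH_\infty\to\HH^1(U,\sO)$ is injective. Suppose that $\beta\in\sH_\infty$ equals $\dbar f$ on $U$. Through each $z\in U$ close to $\partial U$ there is a holomorphic disc $\zeta\mapsto z+\zeta e+\zeta^2e'$ of uniform size on which $\rho\ge\rho(z)+|\zeta|^2/C$. Indeed, take $e\in\ker\partial\rho$ positive for $\mathrm i\partial\dbar\rho$, and choose $e'$ to cancel the holomorphic quadratic term. The boundaries of these discs lie in a compact subset of $U$, so $f$ is bounded by the Cauchy--Pompeiu formula. Thus $\beta$ is in the range of $\dbar$ on $L^2$, and $\beta=0$. By~\eqref{restriction}, we obtain $\dim\sH_\infty\le n$.

By~\eqref{subelliptic} and Rellich's lemma, orthonormal families in $\sH_i$ subconverge in $L^2$ to orthonormal families. The limits are $\dbar$-closed and orthogonal to $\dbar C^\infty(\overline U)$. As $C^\infty(\overline U)$ is dense in the domain of $\dbar$ for the graph norm, they lie in $\sH_\infty$. Hence
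\begin{equation}\label{semicontinuity}
\dim\sH_i\le n\qquad\text{for large }i.
\end{equation}
The same compactness argument for $q=0$, together with $\HH^0(U,\sO)=\C$, gives for large $i$
\begin{equation}\label{poincare}
\|f\|_{L^2}\le C\|\dbar_if\|_{L^2}\qquad\text{if }\int_Uf\,\dd\!\vol_g=0.
\end{equation}

\emph{Step 3: The Albanese map.}
Let $\Lambda$ be the space of constant complex $1$-forms on $T$, which has dimension $2n$. For $\lambda\in\Lambda$, the $(0,1)$-part of $\lambda$ with respect to $J_i$ is $\dbar_i$-closed. Let $\Lambda_i\subset\Lambda$ be the subspace where it equals $\dbar_if_{i,\lambda}$ for an $L^2$ function $f_{i,\lambda}$, which we normalize to have mean zero. This function is unique by~\eqref{poincare}, and $\dim\Lambda_i\ge n$ by~\eqref{semicontinuity}.

Suppose that $\lambda_i\in\Lambda_i$ converges to $\lambda$. By~\eqref{poincare} and interior elliptic estimates, $f_{i,\lambda_i}$ subconverges in $C^\infty_{\rm loc}(U)$ and weakly in $L^2$ to a function $f$ of mean zero with $\dbar f=\lambda^{0,1}$. Then~\eqref{restriction} forces $\lambda^{0,1}=0$ and $f=0$. Consequently $\dim\Lambda_i=n$ for large $i$, the spaces $\Lambda_i$ converge to $\HH^{1,0}(T)$, and $f_{i,\lambda}\to0$ in $C^\infty_{\rm loc}(U)$ uniformly for unit vectors $\lambda\in\Lambda_i$.

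In particular $\Lambda_i$ is the space of $(1,0)$-forms of a constant complex structure close to $J$, which defines $T_i$. Define a map $f_i$ from $U$ to the Lie algebra of $T$ by $\lambda(f_i)=f_{i,\lambda}$ for $\lambda\in\Lambda_i$, and put $a_i(z)=z-f_i(z)$. Then $a_i^*\lambda=\lambda-\dd f_{i,\lambda}$ has type $(1,0)$ for $J_i$, so $a_i$ is holomorphic. For $\gamma\in G$ we have $\gamma^*\Lambda_i=\Lambda_i$ and, by uniqueness, $f_{i,\gamma^*\lambda}=f_{i,\lambda}\circ\gamma$. Since $\gamma$ is affine, this says that $a_i$ is equivariant.
\end{proof}

\section{Characterization of crepant resolutions of torus quotients}\label{sec gap}

We now prove Theorem~\ref{thmB}. We will use the two results below. A \emph{Hartogs figure} in a polydisc $\Delta'\times\Delta\subset\C^{n-1}\times\C$ is a set $(\Delta'\times A)\cup(\Delta''\times\Delta)$, where $\Delta''\subset\Delta'$ is a smaller polydisc and $A\subset\Delta$ is the complement of a smaller closed concentric disc.

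\begin{thm}[Ivashkovich~\cite{Iva92}]\label{ivashkovich}
A meromorphic map from a Hartogs figure to a compact K\"ahler manifold extends meromorphically to the polydisc.
\end{thm}

\begin{thm}[{Dai--Liu~\cite[Theorem~1.1]{DL26}}]\label{dai liu}
Given $n$ and $v>0$, there are $0<b<1/4$ and $\theta>0$ with the following property. Let $B(x,1)$ be a ball of volume at least $v$ in a compact K\"ahler manifold of dimension $n$ with $\mathrm{Ric}\ge-g$. If it is sufficiently close, depending on $n$ and $v$, to the unit ball at the vertex of a metric cone, then there is a holomorphic map $H\colon B(x,2b)\to\C^m$, with $m=m(n,v)$, such that $H(x)=0$, $|H|\le1$, and $|H|\ge\theta$ on $\overline B(x,b)\setminus B(x,b/4)$.
\end{thm}

\begin{proof}[Proof of (B.1)]
Let $(X_i,g_i,J_i)$ be Ricci-flat K\"ahler manifolds of diameter one with $V\ge v$ and $E\to0$. It is enough to show that the conclusion holds along a subsequence. Note that $\int_{X_i}|\Rm|^2\to0$, as the volumes are bounded above. We proceed in five steps.

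\emph{Step 1: The limit is a complex torus quotient.}
By Theorem~\ref{flat limits} and Lemma~\ref{cocompact}, we may assume that $X_i$ converges to $Z=T/G$, where $(T,g)$ is a flat torus and $G$ acts faithfully. Let $q\colon T\to Z$ be the quotient map and $\Sigma\subset T$ the set of points with nontrivial stabilizer.

We use the following facts about noncollapsed limits of Einstein manifolds~\cite{And90,CC97}. The space $Z$ has dimension $2n$ and $\vol X_i\to\vol Z$. No tangent cone is a half-space, so $\Sigma$ has real codimension at least two. The convergence is smooth over $Z^\circ=q(T\setminus\Sigma)$. More precisely, we can choose Gromov--Hausdorff approximations $\psi_i\colon X_i\to Z$ which, over open sets exhausting $Z^\circ$, are diffeomorphisms with inverses $\iota_i$ such that $\iota_i^*g_i\to g$ in $C^\infty_{\rm loc}$.

The pullbacks of the $J_i$ by $\iota_i\circ q$ are $G$-invariant. Being parallel, they subconverge smoothly to a parallel orthogonal complex structure $J$ on $T\setminus\Sigma$. This set is connected, so $J$ is constant. Thus $T$ is a complex torus, $G$ acts holomorphically, and $\Sigma$ is a finite union of translates of subtori.

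\emph{Step 2: The action is free in codimension two.}
Suppose that an irreducible component of $\Sigma$ has complex codimension $k\in\{1,2\}$. The stabilizer $G'$ of its general point has order $\ell\ge2$ and acts freely on the nonzero normal vectors. The image of that point in $Z$ has a neighbourhood $B'(4r)\times B''(2r)/G'$, where $B'$ and $B''$ denote balls in $\C^{n-k}$ and $\C^k$. Set
\[ S=\partial B''(r)/G',\qquad W_i=\psi_i^{-1}\big(B'(3r)\times\overline{B''}(r)/G'\big), \]
and let $\mathrm{pr}$ be the projection to $B'(4r)$. Near $W_i$ there are smooth maps $f_i$ to $\C^{n-k}$, with uniformly bounded differentials, such that $f_i-\mathrm{pr}\circ\psi_i$ tends to zero uniformly and vanishes near $\iota_i(\overline{B'}(2r)\times S)$. To construct them, approximate $\mathrm{pr}\circ\psi_i$ by Lipschitz maps using inf-convolution, smooth these, and interpolate with a fixed cut-off function supported in $Z^\circ$. For each regular value $y\in B'(r)$, the set $N_y=W_i\cap f_i^{-1}(y)$ is a compact oriented $2k$-manifold with boundary $\iota_i(\{y\}\times S)$.

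Modulo $\Z$, the integral of the Chern form $\cc_k(X_i,g_i)$ over $N_y$ is the Cheeger--Simons invariant~\cite{CS85} of the restriction of $TX_i$ to $\partial N_y$. This invariant depends continuously on the connection. It therefore converges, uniformly in $y$, to the invariant of the flat bundle on $S$ defined by the representation $\C^{n-k}\oplus\C^k$ of $G'$. The trivial summand can be dropped. The other summand has rank $k$, and its invariant is computed by pulling back the normalized volume form of the unit sphere along the radial section. The result is $\pm1/\ell$. For large $i$ we conclude that
\[ \Big|\int_{N_y}\cc_k(X_i,g_i)\Big|\ge\frac1{2\ell}. \]
For $k=1$ this is absurd, since the first Chern form vanishes. For $k=2$ we have $|\cc_2(X_i,g_i)|\le C|\Rm|^2$, so the coarea formula gives $\int_{X_i}|\Rm|^2\ge1/C$. This is again a contradiction.

If $\Sigma=\emptyset$, then $X_i$ is diffeomorphic to a flat manifold. Hence $2\cc_2(X_i)=-\mathrm p_1(X_i)=0$ in real cohomology, and $X_i$ is an \'etale torus quotient. From now on we are in Setup~\ref{setup torus}.

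\emph{Step 3: A meromorphic map from a torus.}
We begin with some choices that do not depend on $i$. Fix $r>0$ such that $10|G|r$ is less than the injectivity radius of $T$. Let $p\in T$ and pick $x_i^p\in X_i$ converging to $q(p)$. Small balls around $q(p)$ are balls in a cone, so we can apply Theorem~\ref{dai liu} after rescaling. For large $i$ we obtain holomorphic maps $H_i^p$ on $B(x_i^p,2s_p)$, with $s_p<r$. By the Cheng--Yau gradient estimate there is $0<t_p<s_p/4$ such that
\begin{equation}\label{barrier}
|H_i^p|\le\theta/2\ \text{ on }B(x_i^p,t_p),\qquad|H_i^p|\ge\theta\ \text{ on }\overline B(x_i^p,s_p)\setminus B(x_i^p,s_p/4).
\end{equation}
These maps will only be used in Step~5.

Choose a linear polydisc $P^p\subset B(p,t_p/2)$ centred at $p$ which has a Hartogs figure relatively compact in $T\setminus\Sigma$. This is possible: take the last coordinate axis to meet $\Sigma$ locally at most in $p$, and note that a general parallel disc misses $\Sigma$. Cover $T$ by finitely many smaller concentric polydiscs $Q^p\Subset P^p$. In each nonempty intersection $Q^p\cap Q^{p'}$, pick a point outside $\Sigma$. Join it to the two Hartogs figures by paths in $P^p\setminus\Sigma$ and $P^{p'}\setminus\Sigma$. Finally, choose $c<c_0/3$ so that $U_{3c}$ contains these paths and the closures of the finitely many Hartogs figures.

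Apply Proposition~\ref{rigidity} to $U_c$ and the pullbacks of the $J_i$. For large $i$, the map $a_i$ restricts to an open embedding of $U_{2c}$ whose image contains $U_{3c}$. So
\[ \varphi_i=\iota_i\circ q\circ a_i^{-1}\colon U_{3c}\longrightarrow X_i \]
is $G$-invariant and holomorphic for the complex structure of $T_i$. Moreover $\varphi_i^*g_i\to g$ and $\psi_i\circ\varphi_i\to q$ uniformly on $U_{3c}$.

Real affine maps tending to the identity take $P^p$ to polydiscs $P^p_i\supset Q^p$ in $T_i$ whose Hartogs figures lie in $U_{3c}$. By Theorem~\ref{ivashkovich}, $\varphi_i$ extends meromorphically from each figure to $P_i^p$. The extensions agree with $\varphi_i$ near the chosen paths, hence with each other on the connected sets $Q^p\cap Q^{p'}$. As $U_{3c}$ is connected, they glue to an extension
\[ \varphi_i\colon T_i\dashrightarrow X_i, \]
which is dominant and $G$-invariant. It is holomorphic outside an analytic set $I_i$ of codimension at least two.

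\emph{Step 4: The degree.}
On $T_i\setminus I_i$, write $\varphi_i^*\dd\!\vol_{g_i}=e^{h_i}\,\dd\!\vol_g$. Since $g_i$ is Ricci-flat, $h_i$ is locally the sum of a pluriharmonic function and $\log|\mathrm{Jac}\,\varphi_i|^2$. So $h_i$ is plurisubharmonic. It extends across $I_i$ and is therefore constant. Looking at $U_{3c}$, we see that $h_i\to0$. Thus
\[ \deg\varphi_i=e^{h_i}\,\frac{\vol T}{\vol X_i}\longrightarrow|G|. \]
For large $i$, the induced map $T_i/G\dashrightarrow X_i$ has degree one, so it is bimeromorphic.

\emph{Step 5: The inverse is holomorphic.}
We claim that for large $i$,
\begin{equation}\label{trapped}
\varphi_i(P_i^p\setminus I_i)\subset\overline B(x_i^p,s_p/4).
\end{equation}
Write $P_i^p=\Delta'\times\Delta$. The Hartogs figure is disjoint from $I_i$ and is mapped into $B(x_i^p,t_p)$. In particular $I_i\cap P_i^p$ is proper over $\Delta'$. Its image is analytic of dimension at most $n-2$, so the complement $\Omega\subset\Delta'$ of this image is connected and dense.

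Consider the set of $z'\in\Omega$ such that $\varphi_i(\{z'\}\times\Delta)\subset B(x_i^p,s_p/2)$. It is open and nonempty. If $z'\in\Omega$ lies in its closure, the corresponding disc is mapped into $\overline B(x_i^p,s_p/2)$. By~\eqref{barrier} and the maximum principle, $|H_i^p\circ\varphi_i|\le\theta/2$ on that disc. By~\eqref{barrier} again, the disc is mapped into $B(x_i^p,s_p/4)$. Hence the set is all of $\Omega$, and~\eqref{trapped} follows by density.

Now let $y,y'\in T_i$ correspond to the same point of $X_i$ under the graph of $\varphi_i$. By~\eqref{trapped} we have $d(q(y),q(y'))<5r$ for large $i$. So each fibre of the graph over $X_i$ is a compact analytic subset of a union of $|G|$ balls of radius $5r$ in $T_i$. By the choice of $r$ its connected components lift to $\C^n$, hence it is finite. The graph of $T_i/G\dashrightarrow X_i$ is thus finite and bimeromorphic over the manifold $X_i$, and therefore isomorphic to it.

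We obtain a bimeromorphic morphism $\pi\colon X_i\to T_i/G$. Both canonical classes are numerically trivial, so $\pi$ is crepant by the negativity lemma. The fixed locus of $G$ in $T_i$ is still $\Sigma$, so the action is free in codimension two.
\end{proof}

\begin{proof}[Proof of (B.2)]
Let $\pi\colon X\to T/G$ be a crepant resolution. Choose K\"ahler classes $\beta$ on $T/G$ and $\alpha$ on $X$, and put $\alpha_t=\pi^*\beta+t\alpha$ for $0<t\le1$. Then $\alpha_t^n\ge\beta^n>0$, and the diameters of the Ricci-flat metrics in these classes are bounded above~\cite[Theorem~3.1]{Tos09}. Being crepant, $\pi$ is an isomorphism over the smooth locus. Hence $\cc_2(X)\cdot(\pi^*\beta)^{n-2}=0$ by~\cite[proof of Theorem~A]{CGG22}. It follows that $E(X,\alpha_t)\to0$ as $t\to0$.
\end{proof}

\subsection*{Proof of Corollary~\ref{corC}}

We check that $X$ is not a resolution $\pi\colon X\to T/G$ as in (B.1). In the first two cases $X$ is projective, so $T$ would be an abelian variety. For threefolds this is excluded by~\cite{Ogu96}. For fourfolds, either $G$ acts freely or, by~\cite{Gac22}, a finite \'etale cover of $X$ is the product of an elliptic curve with $X_3$ or $X_7$. In both situations $X$ is not simply connected.

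If $h^{1,1}(X)=1$, the pullback of a K\"ahler class by $\pi$ is K\"ahler, so $\pi$ is an isomorphism. As $G$ contains no reflections, it then acts freely and $\cc_2(X)=0$, contrary to the assumption.

Thus $E(X,\alpha)>\ep(n,v)$. Since $D^4\le(\alpha^n/v)^{2/n}$, the inequality follows.\qed

\section{Open questions}\label{sec open}

\subsection{The gap in the collapsed case}

Theorem~\ref{thmA} needs no volume bound, and it is natural to expect the same of Theorem~\ref{thmB}.

\begin{conj}\label{conj}
The constant $\ep(n,v)$ in Theorem~\ref{thmB} can be chosen independently of $v$.
\end{conj}

Statement (A.2) gives flat models at all scales, but only around most points. To follow the argument of Section~\ref{sec gap}, one would need to enclose the remaining points in a region whose complement is pseudoconcave, with estimates that are uniform under collapse. Example~\ref{example} shows that this region can be asymptotically dense.

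\subsection{Singular spaces}

One can define $E(X,\alpha)$ for a compact klt K\"ahler space with $\cc_1(X)=0$, using the orbifold second Chern class and the singular Ricci-flat metric. We expect Theorem~\ref{thmA} to remain true in that setting. The argument of Section~\ref{sec triangles} would require that almost every one-parameter family of geodesics considered there avoids the singular locus.

\end{document}
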